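\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem*{theointro}{Theorem}
\newtheorem*{propointro}{Proposition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\LL{\mathbb L}\def\PP{\mathbb P}\def\Gm{\mathbb G_m}
\def\cK{\mathcal K}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cV{\mathcal V}
\def\cU{\mathcal U}\def\cI{\mathcal I}\def\cO{\mathcal O}\def\cS{\mathcal S}\def\cG{\mathcal G}
\def\Bt{\C(\widetilde B)}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\ord}{ord}
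\DeclareMathOperator{\Alb}{Alb}\DeclareMathOperator{\divi}{div}

\begin{document}
\title[Ritt's theorem for expanding $q$-difference equations]{Ritt's theorem for expanding $q$-difference equations of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which series solutions of nonlinear $q$-difference equations can satisfy an algebraic differential equation. The $q$-difference equations may be implicit and of any order; we assume that they are expanding, that is, that their topological degree is dominant. We prove that a solution is either differentially transcendental or algebraic over a field generated by theta functions and exponentials with polynomial arguments. This extends Ritt's theorem of 1926 on the equation $y(qz)=R(y(z))$. The main tools are a finiteness theorem for the movable singularities of algebraic differential equations and Gromov's theorem on groups of polynomial growth.
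\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A solution of a difference equation rarely satisfies an algebraic differential equation, and one would like to know all the exceptions. For linear $q$-difference equations over $\C(z)$, this was achieved in stages. Ramis \cite{Ram} dealt with linear differential equations, Hardouin and Singer \cite{HS} with $q$-difference equations of order one, and Dreyfus, Hardouin and Roques \cite{DHR} with those whose Galois group is large. Adamczewski, Dreyfus and Hardouin \cite{ADH} then proved that a Puiseux series solution is differentially transcendental unless it is a rational function of some $z^{1/j}$.

Much less is known about nonlinear equations
\begin{equation}\label{eq:intro}\tag{1}
P\bigl(y(z),y(qz),\dots,y(q^kz)\bigr)=0,\qquad 0\neq P\in\C(z)[y_0,\dots,y_k].
\end{equation}
Here there are real exceptions, such as $e^z$ and $\wp(z)$ for $q=2$. Poincar\'e \cite{Poi} constructed meromorphic solutions of rational systems $F(qz)=R(F(z))$ in any number of unknowns. Ritt \cite{Ritt} settled the case of one unknown: if $\deg R\geq2$, a differentially algebraic solution is built from the exponential or from an elliptic function. Other proofs were given by Casale \cite{Cas} and by Di Vizio and Fernandes \cite{DF}, who also obtained a partial result for algebraic $R$; see \cite{BB} and the survey \cite{Fer} for related equations. These works concern autonomous equations of order one, for which the inverse function satisfies a linear equation. We know of no published classification in higher order.

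Our result uses two definitions. Let $q\in\C^\times$ be different from a root of unity, and let $\LL=\bigcup_j\C((z^{1/j}))$. Suppose that $f\in\LL$ satisfies \eqref{eq:intro}, with $k$ minimal. For every $n\geq1$, there is an irreducible relation
$$P_n\bigl(f(q^{-n}z),f(z),\dots,f(q^{k-1}z)\bigr)=0$$
over $\C(z)$. We call $f$ \emph{expanding} if the degree of $P_n$ in its last $k$ variables, divided by its degree in the first one, tends to $0$ exponentially fast. This is the analogue of the condition of large topological degree in complex dynamics.

Next, let $\Theta\subset\LL$ be the field generated over $\C$ by the $z^{1/j}$ and by all the series
$$e^{w(z)}\,\vartheta\bigl(u_1(z),\dots,u_g(z)\bigr),$$
where $\vartheta$ is a theta function of an abelian variety of dimension $g\geq0$, and $w,u_1,\dots,u_g$ are polynomials in some $z^{1/j}$. The second logarithmic derivatives of $\vartheta$ are abelian functions, so every series algebraic over $\Theta$ is differentially algebraic. Our main result is a converse, see Corollary~\ref{coro:main}.

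\begin{theointro}
Let $f\in\LL$ be expanding and differentially algebraic. Then $f$ is algebraic over $\Theta$. Moreover:
\begin{itemize}
\item if $f$ satisfies an equation $y(q^nz)=R(z,y(z),\dots,y(q^{n-1}z))$ with $R$ rational, then $f\in\Theta$;
\item if $f$ is transcendental over $\C(z)$, then $q$ is an algebraic number all of whose conjugates have modulus $>1$.
\end{itemize}
\end{theointro}

No assumption is made on $|q|$, on the convergence of $f$, or on the behaviour of either equation at $z=0$. The expansion hypothesis can often be read off the equation, see Proposition~\ref{propo:criteria}.

\begin{propointro}
The following series are expanding:
\begin{itemize}
\item the solutions of \eqref{eq:intro} when $P=y_0^d-Q$ with $\deg Q<d$;
\item the solutions of \eqref{eq:intro} when $k=1$, $P$ is irreducible and $\deg_{y_0}P>\deg_{y_1}P$;
\item the elements of $\C(z,F)$, where $F\in\PP^N(\LL)$ satisfies $S(F(qz))=R(F(z))$ for endomorphisms $R,S$ of $\PP^N$ over $\C(z)$ with $\deg R>\deg S\geq1$.
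\end{itemize}
\end{propointro}

In particular, the theorem applies to the Poincar\'e functions of all non-invertible endomorphisms of projective spaces. Ritt's case is $N=1$, $S=\mathrm{id}$, with $R$ defined over $\C$. From order two on, theta functions do occur (Example~\ref{ex:sigma}).

We do not treat equations that are not expanding, such as birational systems. The linear theory is therefore not a special case of our result. The expansion hypothesis cannot simply be dropped, because modular functions then appear (Example~\ref{ex:j}).

The proof has three steps. We first show that an algebraic differential equation has only finitely many kinds of movable algebraic singularities, in the sense of the principal balances of Painlev\'e analysis. In small dimension, such finiteness can be approached by reduction of singularities \cite{MP}; our argument is direct and works in every dimension. It produces a Galois extension which is stable under $z\mapsto qz$ and unramified over a fixed Zariski open set. We then show that expansion forces the monodromy of this extension, for fixed $z$, to have polynomial growth. This follows the plan of the Franks--Shub--Gromov classification of expanding maps of compact manifolds \cite{Gro}, with estimates on average in place of compactness. Finally, Hodge theory and an argument in the style of H\"older's proof for the Gamma function yield a torus bundle over an abelian variety. Such bundles also arise, by other methods, in the study of polarized endomorphisms \cite{MYY,JL}.

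Section~\ref{sec:heights} introduces heights and states the classical theorems that we use. Section~\ref{sec:theta} describes the exceptional solutions geometrically. The three steps occupy Sections~\ref{sec:unram}, \ref{sec:growth} and~\ref{sec:main}, and Section~\ref{sec:appli} contains the applications. The finiteness theorem is proved in Appendix~\ref{app}.

\medskip
\noindent{\bf General conventions.} Fields contain $\C$, and valuations and derivations are trivial on $\C$. A \emph{model} of a finitely generated field is a smooth quasi-projective variety with this function field. ``Almost all'' means all but finitely many. We fix a consistent system of roots of $q$. Then $\sigma(z^a)=q^az^a$ defines an automorphism of the algebraically closed field $\LL$, which commutes with $\delta=z\frac d{dz}$.

\section{Difference fields and heights}\label{sec:heights}

\subsection{Classical results}
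We write $D\leq D'$ when the divisor class $D'-D$ is pseudo-effective. We shall use the following theorems.
\begin{itemize}
\item \emph{Siu} \cite[Theorem 2.2.15]{Laz}. If $D,L$ are nef classes on a projective variety of dimension $d$ and $(L^d)>0$, then $D\leq d\frac{(D\cdot L^{d-1})}{(L^d)}L$.
\item \emph{Ax} \cite{Ax}. Let $A\neq0$ be a complex abelian variety and $u\in\mathrm{Lie}(A)\otimes\C[[t]]$. If $\exp_Au$ lies in no complex translate of a proper abelian subvariety, then $\C(u,\exp_Au)$ has transcendence degree $\geq\dim A+1$.
\item \emph{Jouanolou--Hrushovski} \cite[Section 6]{BLLM}. A finitely generated differential $\C$-domain whose fraction field has constants $\C$ has only finitely many differential prime ideals of height one.
\item \emph{Deligne} \cite[4.2.9]{Del}. For a smooth projective family over a smooth quasi-projective base, the Zariski closure of the monodromy group on $H^1$ has a semisimple identity component.
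\item \emph{Gromov} \cite{Gro}. A finitely generated group of polynomial growth is virtually nilpotent.
\item \emph{Mal'cev} \cite{Seg}. Every subgroup of a virtually polycyclic group is closed in the profinite topology.
\end{itemize}

\subsection{Difference algebra}
A \emph{$q$-field} is an algebraically closed field $\cK$ of finite transcendence degree such that $\C(z)\subset\cK\subset\LL$ and $\sigma\cK=\cK$. A \emph{form} of $\cK$ is a finitely generated extension of $\C(z)$ with algebraic closure $\cK$. A solution $f$ of \eqref{eq:intro} lies in a smallest $q$-field $\cK_f$. If $f$ is differentially algebraic, so is every element of $\cK_f$.

\begin{rem}\label{rem:finite}
The map $a\mapsto q^a$ is injective on $\Q$. Hence a series fixed by a power of $\sigma$ is constant. Similarly, let $v\in\LL^r$ and let $C$ be a complex matrix. If $\sigma v-Cv$ has only finitely many nonzero terms, then so has $v$.
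\end{rem}

\subsection{Heights}
Let $x=(x_0,\dots,x_k)$, with $x_0=z$, be a transcendence basis of a $q$-field $\cK$. For $g\in\cK$, let $P_g\in\C[X_0,\dots,X_k,Y]$ be irreducible with $P_g(x,g)=0$. We set
$$h_i(g)=\deg_{X_i}P_g/\deg_YP_g,\qquad h=h_1+\dots+h_k.$$
Thus $h$ is the Weil height attached to the function field $\overline{\C(z)}(x_1,\dots,x_k)$.

Let $D_g$ be the pull-back under $g$ of the class of a point of $\PP^1$. It is a nef class on any sufficiently high projective model $Y$ of a sufficiently large form. We divide intersection numbers by $[\C(Y):\C(x)]$, so that they do not depend on $Y$. With $H=D_{x_1}+\dots+D_{x_k}$, we have
$$h_i(g)=\Bigl(D_g\cdot\prod_{j\neq i}D_{x_j}\Bigr),\qquad (k-1)!\,h(g)=(D_g\cdot D_z\cdot H^{k-1}).$$
The automorphism $\sigma$ preserves inequalities between classes, fixes $D_z$, and multiplies all intersection numbers by $\Delta=(D_z\cdot D_{\sigma x_1}\cdots D_{\sigma x_k})$.

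Let $\omega_x$ be the pull-back under $x$ of the product Fubini--Study volume form of $(\PP^1)^{k+1}$, normalized to have mass $1$. For $g\neq0$, we set
$$s(g)=\int_Y\log(|g|+|g|^{-1})\,\omega_x.$$

\begin{defi}
The $q$-field $\cK$ is \emph{expanding} if there is $\rho<1$ such that $h(\sigma^{-n}x_j)=O(\rho^n)$ for $1\leq j\leq k$.
\end{defi}

\begin{lem}\label{lem:heights}
Let $\cK$ be expanding and let $g\in\cK^\times$.
\begin{enumerate}
\item[(a)] We have $h(\sigma^{-n}g)=O(\rho^n)$, for every choice of the basis $x$. Every $q$-subfield of $\cK$ is expanding.
\item[(b)] If $\cB$ is a $q$-subfield of $\cK$ and $g\notin\cB$, then the $\sigma^{-n}g$, $n\geq0$, do not lie in a finitely generated extension of $\cB$.
\item[(c)] For every $\varepsilon>0$, we have $s(\sigma^{-n}g)=O(e^{\varepsilon n})$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The class $H+D_z$ is big, so $D_g\leq C(H+D_z)$ for some $C$. We apply $\sigma^{-n}$ and intersect with $D_z\cdot H^{k-1}$. Since $D_z^2=0$, we get $h(\sigma^{-n}g)\leq C\sum_jh(\sigma^{-n}x_j)$. For another basis $x'$ we have $H'\leq C(H+D_z)$, whence $h'\leq C'h$. For a subfield, we use a basis of $\cK$ that extends one of the subfield.

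(b) We choose $x$ so that $x_0,\dots,x_l$ is a basis of $\cB$. If $g'\notin\cB$ has degree at most $N$ over $\cB(x)$, then $\sum_{i>l}h_i(g')\geq1/N$. We conclude by (a).

(c) For $t>0$, Siu's inequality with $L=H+tD_z$ gives $D_g\leq(h_0(g)+th(g))(D_z+H/t)$. Intersecting with $\Delta^{-1}D_{\sigma x_1}\cdots D_{\sigma x_k}$, we find
$$h_0(\sigma^{-1}g)\leq(1+c/t)\bigl(h_0(g)+th(g)\bigr),$$
where $c$ depends neither on $g$ nor on $t$. The sequence $h(\sigma^{-n}g)$ is bounded and $t$ is arbitrary, so $h_0(\sigma^{-n}g)=O(e^{\varepsilon n})$.

On a fixed projective model, $\omega_{\sigma x}-\omega_x=dd^c\beta$ for a smooth $(k,k)$-form $\beta$. The current $dd^c\log(|g|+|g|^{-1})$ is the difference of two positive closed currents, each of class $2D_g$. We bound $\pm\beta$ by a multiple of the $k$-th power of a K\"ahler form. Stokes' formula then gives
$$s(\sigma^{-1}g)-s(g)=\int\log(|g|+|g|^{-1})(\omega_{\sigma x}-\omega_x)\leq C\bigl(h_0(g)+h(g)\bigr),$$
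with $C$ independent of $g$. Summing these inequalities proves (c).
\end{proof}

By (a), a series $f$ is expanding in the sense of the introduction if and only if $\cK_f$ is expanding. The two halves of the proof of (c) adapt arguments of Dang \cite{Dang} and of Dinh and Sibony \cite{DS}.

\section{Theta varieties}\label{sec:theta}

\subsection{Definitions}
Let $A$ be a complex abelian variety. A point $P\in A(\LL)$ is \emph{special} if it lies in no complex translate of a proper abelian subvariety, and $m\,\sigma P=\varphi(P)+b$ for some integer $m\geq1$, some isogeny $\varphi$ of $A$ and some $b\in A(\C)$.

\begin{lem}\label{lem:special}
If $P$ is special, then $P=\exp_Au$ where $u$ is polynomial in some $z^{1/j}$, and $(P,z)$ is a generic point of $A\times\Gm$.
\end{lem}

\begin{proof}
As $A$ is proper, $P=\exp_Au$ for a power series $u$ in some $z^{1/j}$. Since $m\sigma u-d\varphi(u)$ is constant, $u$ is polynomial by Remark~\ref{rem:finite}. The last assertion follows from Ax's theorem.
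\end{proof}

A \emph{torus bundle} is a principal $\Gm^r$-bundle $B$ over an abelian variety $A$. We recall some standard facts. The group $\pi_1(B)$ is finitely generated and nilpotent. Every line bundle on $B$ comes from $A$. A connected finite \'etale cover $B_1\to B$ is again a torus bundle; the covering map is equivariant for an isogeny of tori and induces a finite \'etale map $A_1\to A$.

\begin{defi}
A \emph{theta variety} is a torus bundle $B$ with a generic point $P\in B(\LL)$ such that $z\in\C(P)$ and the following holds. There are a connected variety $B_1$, finite \'etale maps $p,p':B_1\to B$ and a point $P_1\in B_1(\LL)$ with $p(P_1)=P$ and $p'(P_1)=\sigma P$.
\end{defi}

For instance, a special point makes $A\times\Gm$ a theta variety. Conversely, for any theta variety, the image of $P$ in $A$ is special. Connected finite \'etale covers of theta varieties are theta varieties.

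We identify $\C(B)$ with $\C(P)$ and denote its algebraic closure by $\cB$; this is a $q$-field. Let $\Bt\subset\cB$ be the union of the function fields of the finite \'etale covers of $B$. Let $\cV_B$ be the set of $\Q$-valued valuations of $\cB$ that extend $\ord_D$ for some prime divisor $D$ of $B$. Both $\Bt$ and $\cV_B$ are stable under $\sigma^{\pm1}$.

\subsection{Two lemmas}

\begin{lem}\label{lem:theta}
If $B$ is a theta variety, then $\Bt\subset\Theta$.
\end{lem}

\begin{proof}
It suffices to treat $\C(B)$. The images of $P$ and $P_1$ in $A$ and $A_1$ are of the form $\exp u$ and $\exp u_1$. We have $u=\ell(u_1)$ and $\sigma u=\ell'(u_1)$ for suitable affine lifts $\ell,\ell'$ of the two maps $A_1\to A$. By Lemma~\ref{lem:special}, $u$ and $u_1$ are polynomial. Hence $\C(A)\subset\Theta$.

Write $\C(B)=\C(A)(y_1,\dots,y_r)$, where the $y_i$ are eigenvectors of the torus for a basis of characters. The divisor of $y_i$ comes from $A$, so it is the divisor of a quotient $\vartheta_i$ of theta functions. For suitable integers $m\geq1$ and $m_{ij}$, the function $p'^*y_i^m/\prod_jp^*y_j^{m_{ij}}$ comes from $A_1$. Comparing divisors, we see that it equals
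$$e^{Q_i}(\vartheta_i\circ\ell')^m\Big/\prod_j(\vartheta_j\circ\ell)^{m_{ij}}$$
for a polynomial $Q_i$ of degree at most $2$. The series $v_i=\delta\log(y_i/\vartheta_i(u))$ therefore satisfy $m\sigma v_i=\sum_jm_{ij}v_j+\delta(Q_i(u_1))$. They have no negative powers of $z$ and their constant terms are rational. By Remark~\ref{rem:finite}, they are polynomial. Thus $y_i=z^{a_i}e^{w_i}\vartheta_i(u)$ with $a_i\in\Q$ and $w_i$ polynomial.
\end{proof}

The next lemma replaces, in H\"older's argument, the fact that $z\mapsto qz$ has no finite orbit in $\C^\times$.

\begin{lem}\label{lem:holder}
Let $\Sigma\subset\cV_B$ be stable under $\sigma^{\pm1}$ and under an open subgroup of $\Gal(\cB/\C(B))$. If $\Sigma$ lies above finitely many divisors of $B$, then $\Sigma$ is empty.
\end{lem}

\begin{proof}
We may saturate $\Sigma$ under $\Gal(\cB/\Bt)$, which is normalized by $\sigma$. After replacing $B$ by a cover, $\Sigma$ then consists of all the valuations above the components of a reduced divisor $D$, and $p^*D=p'^*D$.

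The divisor $D$ is the zero divisor of a section $e$ of a line bundle coming from $A$. Let $e=\sum e_\chi$ be its decomposition into nonzero eigenvectors of the torus. The section $p'^*e/p^*e$ is invertible on each fiber, so it is an eigenvector. It follows that $\sigma$ permutes the finitely many functions $e_\chi/e_{\chi'}$. By Remark~\ref{rem:finite}, they are constant. So there is only one $\chi$, and $D$ comes from $A$.

Let $\vartheta$ be a theta function with divisor $D$. In the notation of the previous proof, $\vartheta\circ\ell'=e^Q\,\vartheta\circ\ell$ with $\deg Q\leq2$. Hence the third partial derivatives of $\log\vartheta$ span a finite dimensional $\sigma$-stable subspace of $\C(A)$. By Remark~\ref{rem:finite}, they are algebraic over $\C(z)$. By Lemma~\ref{lem:special}, they are constant. So $\vartheta$ has no zeros, and $D=0$.
\end{proof}

\section{An unramified extension}\label{sec:unram}

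\subsection{Balances}\label{sec:balances}
Let $E$ be a finitely generated field of transcendence degree $n$ with a derivation $\delta$. A nontrivial valuation of $E$ is \emph{divisorial} if its residue field has transcendence degree $n-1$. It is then a multiple of $\ord_D$ for a prime divisor $D$ of some model, and its restriction to any subfield is trivial or divisorial.

\begin{defi}
A \emph{balance} of $E$ is a divisorial valuation of the form $\nu=\ord_t\circ\psi$, where $\psi:(E,\delta)\to(\kappa((t^{1/e})),d/dt)$ is a differential embedding, for some field $\kappa$ and some $e\geq1$.
\end{defi}

Let $\widehat E$ be the closure of $\psi(E)$, and let $\tau$ be a uniformizer. The derivation $(\delta\tau)^{-1}\delta$ preserves the valuation ring. By Taylor's formula, $\widehat E=\kappa_0((\tau))$ with $\kappa_0=\widehat E\cap\kappa$. Integrating $dt/d\tau=1/\delta\tau$, we see that $t\in\widehat E$. So we may assume that $\nu(E^\times)=\frac1e\Z$ and that $\kappa$ is a finite extension of $\kappa_0$. Thus a balance is a family of Puiseux solutions with $n-1$ parameters. Since $\nu(\delta\tau)=\nu(\tau)-1$, it is determined by its valuation ring.

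We call $\nu$ \emph{unbranched} if $e=1$. If $\delta$ is regular at the generic point of a prime divisor $D$ and is not tangent to $D$, then $\ord_D$ is an unbranched balance. The following theorem is proved in Appendix~\ref{app}.

\begin{theo}\label{theo:balances}
Let $X$ be a projective model of $E$. Almost all balances of $E$ are of the form $\ord_D$, where $D$ is a prime divisor of $X$.
\end{theo}

Let $\cE$ be an algebraic closure of $E$. A \emph{balance of $\cE$} is an extension of a balance of $E$. By Puiseux's theorem, it is given by a differential embedding of $\cE$ into a field of Puiseux series. So it restricts to a balance on every finitely generated differential subfield $E'$ with algebraic closure $\cE$. If $\nu$ is unbranched on such an $E'$, we denote by $I_\nu\subset\Gal(\cE/E')$ its inertia group. The fixed field of $I_\nu$ consists of the elements whose expansion involves only integral powers of $t$. Hence $I_\nu$ does not depend on $E'$.

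\subsection{Construction of the extension}

\begin{propo}\label{propo:unram}
Let $\cK$ be a $q$-field whose elements are differentially algebraic, and let $B$ be a theta variety with $\C(B)\subset\cK$. There are a form $K\supset\C(B)$, a Galois extension $M\subset\cK$ of $K$, and a set $\cV$ of $\Q$-valued valuations of $\cK$ with the following properties.
\begin{enumerate}
\item[(a)] $\sigma M=M$ and $\Bt\subset M$. The set $\cV$ is stable under $\sigma^{\pm1}$ and $\Gal(\cK/K)$.
\item[(b)] Each $\nu\in\cV$ is divisorial on $K$ and takes integral values on $M^\times$.
\item[(c)] The set $\cV|_K$ differs by a finite set from the set of all $\ord_D$, where $D$ ranges over the prime divisors of a model of $K$.
\item[(d)] The group $\Gal(\cK/M)$ is topologically generated by open subgroups of inertia groups of elements of $\cV$.
\end{enumerate}
In particular, $M$ is \'etale over some model of $K$. These properties persist when $K$ is replaced by a finite extension contained in $M$.
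\end{propo}

\begin{proof}
Let $E\subset\LL$ be the differential field generated by a form of $\cK$ containing $\C(B)$. It is finitely generated, its constants are $\C$, and its algebraic closure $\cE$ is a $q$-field. Set $G=\Gal(\cE/E)$. The group $\cG$ generated by $G$ and $\sigma$ commutes with $\delta$ and preserves $\cK$ and $\Bt$.

Consider the balances of $\cE$ which are unbranched on $E$ and whose restriction to $\cB$ is trivial or belongs to $\cV_B$. Let $\cS$ be the union of their $\cG$-orbits, and let $\cI=\bigcup_{\nu\in\cS}I_\nu$. The set $\cI\subset\cG$ is stable under conjugation by $\cG$, and its elements fix $\Bt$ pointwise.

We claim that $G$ has finite index in the group $G_1=\langle\cI\rangle G$. If $\nu\in\cS$ is unbranched on $E$, then $I_\nu\subset G$. By Theorem~\ref{theo:balances}, the other $\nu\in\cS$ form finitely many $G$-orbits. Each $I_\nu$ lies in a conjugate of $G$, and these conjugates are commensurable with $G$. Hence $\cI\subset g_1G\cup\dots\cup g_rG$ for some $g_i\in\cI$, and there is $N\geq1$ with $g_i^N\in G$ for all $i$.

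We now argue as in Dietzmann's lemma. Let $s_1,\dots,s_m\in\cI$. Moving the elements of $G$ to the right by conjugation, we can write $s_1\cdots s_mG=g_{i_1}\cdots g_{i_m}G$. If $m>r(N-1)$, some $g_i$ occurs $N$ times. Moving these occurrences to the right, we represent the same coset by a product of $m-N$ elements of $\cI$. This proves the claim.

It follows that the fixed field $K$ of $G_1$ in $\cK$ is a form, and that $G_1$ maps onto $\Gal(\cK/K)$. Let $M$ be the fixed field of $\cI$ in $\cK$, and let $\cV$ be the set of nontrivial restrictions to $\cK$ of elements of $\cS$. Properties (a), (b) and (d) hold by construction.

For (c), recall that under a dominant rational map $X\dashrightarrow Y$, almost all the valuations $\ord_D$ of $X$ restrict to the trivial valuation or to some $\ord_{D'}$ of $Y$, and almost all $D'$ are obtained. We first apply this to $\C(B)\subset E$. Together with Theorem~\ref{theo:balances} and the theorem of Jouanolou--Hrushovski, it shows that $\cS|_E$ differs by a finite set from the set of all $\ord_D$ of a model of $E$. We then apply it to $K\subset E$ and obtain (c). The \'etaleness of $M$ follows from (b), (c) and the purity of the branch locus.
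\end{proof}

\section{Monodromy of expanding fields}\label{sec:growth}

\begin{propo}\label{propo:growth}
Let $K$ be a form of an expanding $q$-field $\cK$, and let $M\subset\cK$ be a Galois extension of $K$ with $\sigma M=M$. Let $U$ be a model of $K$ over which $M$ is \'etale, and on which a transcendence basis $x=(z,x_1,\dots,x_k)$ defines an \'etale map to $\C^{k+1}$. Let $\gamma_1,\dots,\gamma_l$ be smooth loops in $U$ with the same base point, along which $z$ is constant. Then their images generate a virtually nilpotent subgroup $\Gamma$ of $\Gal(M/K)$.
\end{propo}

We start with a criterion for a loop to be trivial. A \emph{grid} is a translate of the partition of the cylinder $\C/2\pi i\Z$ into squares of side $2\pi/N$.

\begin{lem}\label{lem:small}
There are $g_1,\dots,g_m\in K^\times$ and $N\geq1$ with the following property. If, along a loop in $U$, each $g_j$ is regular and nonzero and $\log g_j$ stays in one square of a grid, then the loop is null-homotopic in $U$.
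\end{lem}

\begin{proof}
Let $Y$ be a smooth projective compactification of $U$ with a simple normal crossing boundary. We cover $Y$ by finitely many polydiscs whose coordinates are rational functions, and in which the boundary is a union of coordinate hyperplanes. We take for the $g_j$ all these coordinates and the ratios of the homogeneous coordinates of $Y$. If $N$ is large, a loop as in the statement has small diameter, so it lies in one polydisc. It does not wind around any coordinate hyperplane.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propo:growth}]
Let $U_n\to U$ be the finite \'etale cover with function field $K_n=K\cdot\sigma^{-n}K\subset M$. Its degree $d_n$ is at most $d_1^n$. The embedding $\sigma^{-n}:K\to K_n$ defines a rational map $\beta_n:U_n\dashrightarrow U$.

For $w$ in a small ball $W\subset\C^{k+1}$, we lift the translated loops $x\circ\gamma_s+w$ to loops in $U$ close to the $\gamma_s$. Their lifts to $U_n$ are the $ld_n$ edges of a Schreier graph of $\Gamma$ with $d_n$ vertices. For $w$ outside a null set, these edges avoid any given proper subvariety of $U_n$. We write $\mathbf E$ for the average over $w\in W$ and over the edges.

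\emph{Most edges have short images.} Let $g$ be one of the $\sigma^{-n}g_j$. For an edge, let $L$ be the value of $1+\bigl|\log|g|\bigr|$ at its origin, and set
$$\lambda=\int|d\log g|,\qquad \lambda'=\int\frac{|d\log g|}{(1+\log^2|g|)^{1/2}}.$$
Clearly $\mathbf E(L)\leq C(1+s(g))$; here and below $C$ does not depend on $n$. We also have the length--area estimate $\mathbf E(\lambda'^2)\leq Ch(g)$, in the spirit of \cite{BD}. Indeed, $z$ is constant along the edge, so the Cauchy--Schwarz inequality gives
$$\lambda'^2\leq C\sum_{i=1}^k\int_0^1\frac{|\partial g/\partial x_i|^2}{|g|^2(1+\log^2|g|)}\,dt,$$
where $t$ parametrizes the edge. Fix $t$ and $i$, sum over the edges, and integrate over $w$. The function $|\zeta|^{-2}(1+\log^2|\zeta|)^{-1}$ is integrable on $\C$. By a change of variables, the result is therefore at most a constant times the degree of the map $(g,(x_j)_{j\neq i})$ on $U_n$. This degree is $d_n[K:\C(x)]h_i(g)$, and the estimate follows.

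Along the edge, $\operatorname{arsinh}\log|g|$ varies by at most $\lambda'$. So $\lambda\leq3L\lambda'$ when $\lambda'\leq1$, and $\min(1,\lambda)\leq(3L\lambda')^{1/2}$ in all cases. By Lemma~\ref{lem:heights}(a) and (c), there is $\eta<1$ such that
$$\mathbf E\bigl(\min(1,\lambda)\bigr)\leq\sqrt3\,\mathbf E(L)^{1/2}\,\mathbf E(\lambda'^2)^{1/4}\leq C\eta^n.$$

\emph{Cutting the graph.} We choose a grid at random, and delete each edge along which some $\log\sigma^{-n}g_j$ meets the boundary of a square. A path of length $\lambda$ meets such a boundary with probability at most $N\min(1,\lambda)$. So, for some $w$ and some grid, at most $C\eta^nd_n$ edges are deleted.

Let $\gamma$ be a closed walk in the remaining graph. By Lemma~\ref{lem:small}, $\beta_n\circ\gamma$ is null-homotopic in $U$. Hence, for every finite extension $K'\subset M$ of $K$, the walk $\gamma$ lifts to closed loops in the cover of $U_n$ with function field $K_n\cdot\sigma^{-n}K'$. These fields exhaust $M$, because $\sigma^{-n}M=M$. So the word read along $\gamma$ is trivial in $\Gamma$. Each connected component of the remaining graph therefore embeds in the Cayley graph of $\Gamma$. By the pigeonhole principle, one of them gives a nonempty set $F\subset\Gamma$ with
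$$|F|\leq d_1^n,\qquad |F\gamma_s\setminus F|\leq C\eta^n|F|\quad(1\leq s\leq l).$$

\emph{Growth.} We conclude as in \cite{CS}. If $\gamma\in\Gamma$ has word length at most $R_n=\eta^{-n}/(2C)$, then $|F\gamma\cap F|\geq|F|/2$. Since $\sum_\gamma|F\gamma\cap F|=|F|^2$, the ball of radius $R_n$ has at most $2d_1^n$ elements. Thus $\Gamma$ has polynomial growth, and Gromov's theorem applies.
\end{proof}

\section{Differentially algebraic expanding fields}\label{sec:main}

\begin{theo}\label{theo:main}
Let $\cK$ be an expanding $q$-field whose elements are differentially algebraic. Then $\cK$ is the algebraic closure of the function field of a theta variety.
\end{theo}

\begin{proof}
By Lemma~\ref{lem:special}, the abelian varieties with a special point defined over $\cK$ have bounded dimension. Let $g$ be the largest dimension. There are theta varieties $B\to A$ with $\C(B)\subset\cK$ and $\dim A=g$, and we choose one of maximal dimension. We assume that $\cB\neq\cK$, and we shall construct a larger one. Let $K,M,\cV$ be given by Proposition~\ref{propo:unram}; the letters (a)--(d) refer to its properties.

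\smallskip
\emph{Step 1: every $\mu\in\cV_B$ extends to an element of $\cV$.} By (a) and (c), the set of those that do not extend satisfies the hypotheses of Lemma~\ref{lem:holder}. So it is empty. By (b) and purity, it follows that $M\cap\cB=\Bt$.

We shall replace $K$ several times by a finite extension contained in $M$. From now on, $B$ is always replaced by its \'etale cover with function field $K\cap\cB$.

\smallskip
\emph{Step 2: the monodromy group.} Let $U$ be a model of $K$ as in Proposition~\ref{propo:growth}. After shrinking it, we may assume that $U$ maps onto an open subset $B^\circ$ of $B$, that it is the complement of a relative normal crossing divisor in a smooth projective family over $B^\circ$, and that it has a finite \'etale multisection. Let $Z$ be a general fiber; it is connected. Let $\Gamma$ and $\Gamma_Z$ be the images of $\pi_1(U)$ and $\pi_1(Z)$ in $\Gal(M/K)$.

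The normal subgroup $\Gamma_Z$ is finitely generated, and it is virtually nilpotent by Proposition~\ref{propo:growth}. Its closure is $\Gal(M\cB/K\cB)$. As $\sigma M=M$, Lemma~\ref{lem:heights}(b) shows that $\Gamma_Z$ is infinite.

Let $D$ be a prime divisor of $B$ outside $B^\circ$. By Step 1, some $\nu\in\cV$ restricts to $\ord_D$. Then $\nu(K^\times)=\nu(M^\times)=\Z$. So a small loop around the divisor of $\nu$ is trivial in $\Gamma$, and it projects to a meridian of $D$. Hence $\Gamma/\Gamma_Z$ is a quotient of $\pi_1(B)$. In particular, it is nilpotent and $\Gamma$ is virtually polycyclic.

By (d), the kernel of $\widehat{\pi_1(U)}\to\Gal(M/K)$ is topologically generated by conjugates of powers of small loops around divisors. These powers lie in $\pi_1(U)$, so $\Gal(M/K)$ is the profinite completion of $\Gamma$. By Mal'cev's theorem, $\Gal(M\cB/K\cB)$ is the profinite completion of $\Gamma_Z$. Enlarging $K$ amounts to passing to an arbitrary subgroup of finite index of $\Gamma$. We may thus assume that $\Gamma_Z$ is nilpotent.

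\smallskip
\emph{Step 3: the Albanese variety.} Let $Y\supset U$ be a projective model with a normal crossing boundary. By (d), the function fields of the finite \'etale covers of $Y$ lie in $M$. So $\dim\Alb(Y)$ is bounded by the Hirsch length of $\Gamma$, and we may assume that it does not increase when $K$ is enlarged. Let $P'\in\Alb(Y)(K)$ be the point given by the Albanese map. Both $P'$ and $\sigma P'$ factor through the Albanese variety of a projective model of $K\cdot\sigma K$, by isogenies composed with translations. Hence $P'$ is special. By the choice of $g$, the morphism $\pi:Y\to A$ induces an isogeny $\Alb(Y)\to A$. This remains true when $K$ is enlarged.

\smallskip
\emph{Step 4: some $y\in M\setminus\cB$ has all its roots in $M\cB$.} The space $V=\mathrm{Hom}(\Gamma_Z,\Q)\subset H^1(Z,\Q)$ is nonzero, and $\pi_1(B^\circ)$ acts on it through the nilpotent group $\Gamma/\Gamma_Z$. Let $\overline Z$ be the projective fiber. By Deligne's theorem, the monodromy on $V\cap H^1(\overline Z,\Q)$ is finite. The monodromy on $H^1(Z,\Q)/H^1(\overline Z,\Q)$ is also finite, since residues embed this space in a permutation representation. So, whether or not $V$ meets $H^1(\overline Z,\Q)$, it contains a vector $c\neq0$ with finite orbit. After enlarging $K$, we may assume that $c$ is invariant.

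The multisection makes $H^2(B^\circ,\Q)\to H^2(U,\Q)$ injective. By the Leray spectral sequence, $c$ is the restriction of a class $\tilde c\in H^1(U,\Q)$. The residue of $\tilde c$ is a homologically trivial divisor on $Y$. By Step 3, after multiplying $c$ by a positive integer, this residue equals $\divi(y)+\pi^*D$, with $y\in K^\times$ and $D$ algebraically trivial on $A$. The divisor $D$ is the residue of a class $c'\in H^1(A\setminus|D|,\Q)$. The class
$$\tilde c-\frac1{2\pi i}\frac{dy}y-\pi^*c'$$
has no residues. So it comes from $H^1(Y,\Q)=\pi^*H^1(A,\Q)$ and vanishes on $Z$. Thus $c$ is the winding number of $y$ on $Z$. It follows that $y\notin\cB$, and that the covers of $Z$ defined by the roots of $y$ correspond to finite quotients of $\Gamma_Z$. By Step 2, these roots lie in $M\cB$.

\smallskip
\emph{Step 5: new coordinates.} Let $\cU$ be the group of elements of $M^\times$ all of whose roots lie in $M\cB$. It is stable under $\sigma^{\pm1}$ and $\Gal(\cK/K)$. The group $\cU/\Bt^\times$ is torsion free and nonzero. By Kummer theory, its rank $r$ is at most the Hirsch length of $\Gamma_Z$. Let $y_1,\dots,y_r\in\cU$ be independent in this group; we may assume that they lie in $K$. We have
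\begin{equation}\label{eq:monomial}
(\sigma y_i)^m=a_i\prod_jy_j^{m_{ij}},\qquad m\geq1,\quad a_i\in\Bt^\times,\quad\det(m_{ij})\neq0.
\end{equation}

We claim that the $y_i$ are algebraically independent over $\cB$. We choose consistent roots and define $y^\chi$ for $\chi\in\Q^r$. Then $\sigma(y^\chi)\in\cB^\times y^{\alpha\chi}$ for some $\alpha\in\mathrm{GL}_r(\Q)$. Suppose that $(y^\chi)_{\chi\in X}$ is a minimal linearly dependent family over $\cB$. The same is then true for each set $\alpha^{-n}X$. The $y^\chi$ are eigenvectors of the absolute Galois group of $\cB(y_1,\dots,y_r)$, and the members of a minimal dependent family have the same character. So, for distinct $\chi,\chi'\in X$, all the $\sigma^{-n}(y^{\chi-\chi'})$ lie in $\cB(y_1,\dots,y_r)$. This contradicts Lemma~\ref{lem:heights}(b) and proves the claim.

\smallskip
\emph{Step 6: a larger theta variety.} Consider the set of those $\mu\in\cV_B$ that have two extensions in $\cV$ with different restrictions to $\cU$. By (c), above almost every divisor of $B$, all the elements of $\cV$ vanish on the $y_i$. So Lemma~\ref{lem:holder} applies, and this set is empty. Using Step 1, we can therefore define divisors
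$$D_i=\sum_D\nu_D(y_i)\,D$$
on $B$, where $\nu_D$ is any element of $\cV$ that restricts to $\ord_D$. We choose $p,p':B_1\to B$ as in the definition of a theta variety, with $a_i\in\C(B_1)$. Applying the valuations of $\cV$ to \eqref{eq:monomial}, we get
\begin{equation}\label{eq:divisors}
m\,p'^*D_i=\divi(a_i)+\sum_jm_{ij}\,p^*D_j.
\end{equation}

Let $B'\to B$ be the $\Gm^r$-bundle with local fiber coordinates $y_i/f_i$, where $f_i$ is a local equation of $D_i$. Line bundles on $B$ come from $A$, so $B'$ is a torus bundle over $A$. By Step 5, $(P,y_1,\dots,y_r)$ is a generic point of $B'$. By \eqref{eq:divisors}, the equations \eqref{eq:monomial} have invertible coefficients when written in local fiber coordinates. They thus define a subvariety of $p^*B'\times_{B_1}p'^*B'$ whose two projections to $B'$ are finite and \'etale. Hence $B'$ is a theta variety. This contradicts the maximality of $\dim B$.
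\end{proof}

\section{Applications}\label{sec:appli}

\subsection{Criteria for differential transcendence}

\begin{coro}\label{coro:main}
Let $f\in\LL$ be expanding and differentially algebraic.
\begin{enumerate}
\item[(a)] The series $f$ is algebraic over $\Theta$.
\item[(b)] If $\sigma^nf\in\C(z,f,\dots,\sigma^{n-1}f)$ for some $n$, then $f\in\Theta$.
\item[(c)] If $f$ is transcendental over $\C(z)$, then $q$ is algebraic and all its conjugates have modulus $>1$.
\end{enumerate}
\end{coro}

\begin{proof}
By Theorem~\ref{theo:main}, $\cK_f=\cB$ for a theta variety $B\to A$. Lemma~\ref{lem:theta} gives (a).

In case (b), $L=\Bt(f,\sigma f,\dots)$ is a finite extension of $\Bt$ with $\sigma L\subset L$. Comparing degrees gives $\sigma L=L$. By Lemma~\ref{lem:holder}, every $\mu\in\cV_B$ takes integral values on $L^\times$. By purity, $L=\Bt\subset\Theta$.

For (c), it suffices to find a rational matrix $\alpha$ such that $\alpha^{-n}\to0$ and some $q^a$ with $a>0$ is an eigenvalue of $\alpha$. Suppose first that $A\neq0$, and let $P=\exp u$ be its special point. There is $\alpha\in\mathrm{End}(A)\otimes\Q$ such that $\sigma u-\alpha u$ is constant. So some $q^a$ is an eigenvalue of $\alpha$ on $H_1(A,\Q)$. For an ample class $\mathcal L$ on $A$, set $\hat h(Q)=(Q^*\mathcal L\cdot D_z\cdot H^{k-1})$. By Lemma~\ref{lem:special}, $\beta\mapsto\hat h(\beta P)$ is a positive definite rational quadratic form on $\mathrm{End}(A)\otimes\Q$. As in Lemma~\ref{lem:heights}(a), $\hat h(\alpha^{-n}P)=\hat h(\sigma^{-n}P)\to0$. Hence $\alpha^{-n}\to0$.

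If $A=0$, the coordinates of the torus $B$ are $c_iz^{a_i}e^{w_i}$, with $w_i$ polynomial and $w_i(0)=0$. The $\Q$-span $W$ of the $w_i$ is nonzero and $\sigma$-stable, and some $q^a$ is an eigenvalue of $\alpha=\sigma|_W$. The seminorm $w\mapsto h(e^w)$ is bounded below on the nonzero points of a lattice, so it extends to a norm on $W\otimes\R$. Again $\alpha^{-n}\to0$.
\end{proof}

\begin{propo}\label{propo:criteria}
A series $f\in\LL$ is expanding in each of the following cases.
\begin{enumerate}
\item[(a)] $f^d=Q(f,\sigma f,\dots,\sigma^kf)$, where $Q\in\C(z)[y_0,\dots,y_k]$ has total degree $<d$.
\item[(b)] $P(f,\sigma f)=0$, where $P\in\C(z)[y_0,y_1]$ is irreducible and $\deg_{y_0}P>\deg_{y_1}P$.
\item[(c)] $f\in\C(z,F)$, where $F\in\PP^N(\LL)$ satisfies $S(\sigma F)=R(F)$ for endomorphisms $R,S$ of $\PP^N$ over $\C(z)$ with $\deg R>\deg S\geq1$.
\end{enumerate}
\end{propo}

\begin{proof}
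We may assume that $f$ is transcendental. In case (a), let $v$ be one of the valuations that define the Weil height $h$, and set $m_j=\max(0,-v(\sigma^jf))$. As $v$ is trivial on $\C(z)$, the equation gives $m_j\leq(1-1/d)\max(m_{j+1},\dots,m_{j+k})$. Hence $m_{-n}\leq(1-1/d)^{n/k}(m_0+\dots+m_{k-1})$, and we sum over $v$.

In case (b), $h$ is the normalized degree of a function on a curve over $\overline{\C(z)}$. So $h(\sigma^{-n}f)=(\deg_{y_1}P/\deg_{y_0}P)^nh(f)$.

In case (c), $R$ and $S$ are finite, so the algebraic closure of $\C(z,F)$ is a $q$-field. An endomorphism defined over $\C(z)$ multiplies the Weil height of points by its degree. So $h(\sigma^{-n}F)=(\deg S/\deg R)^nh(F)$, and we apply Lemma~\ref{lem:heights}(a).
\end{proof}

Replacing $q$ by $1/q$ gives the symmetric statements. For instance, Corollary~\ref{coro:main}(a) applies to all irreducible equations of order one with unequal partial degrees. In case (c) with $S=\mathrm{id}$, the subfield $\C(z,f,\sigma f,\dots)$ of $\C(z,F)$ is finitely generated. Hence each element of $\C(z,F)$ is differentially transcendental or belongs to $\Theta$.

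\subsection{Examples}

\begin{ex}
The equation $y(q^2z)=y(qz)+y(z)^2+z$ has a unique solution $f\in z\C[[z]]$. If $f$ were algebraic, the proof of Corollary~\ref{coro:main}(b), with $B=\Gm$, would show that it is rational. Comparing degrees at infinity rules this out. So $f$ is differentially transcendental whenever $q$ is transcendental or has a conjugate of modulus $\leq1$, for instance when $q=1/2$ or $q=(1+\sqrt5)/2$.
\end{ex}

\begin{ex}\label{ex:sigma}
Let $q=2$. The Weierstrass sigma function $\varsigma$ satisfies $\varsigma(2z)=-\wp'(z)\varsigma(z)^4$, hence an equation \eqref{eq:intro} of order two. We have $h(\wp'(2^{-n}z))=O(4^{-n})$, and so $h(\varsigma(2^{-n}z))=O(n4^{-n})$. Thus $\varsigma$ is expanding, and theta functions are needed in the statement of our theorem.
\end{ex}

\begin{ex}\label{ex:j}
Let $f(z)=j\bigl(i\frac{1+z}{1-z}\bigr)$, where $j$ is the modular invariant, and let $q=(3+4i)/5$. The map $z\mapsto qz$ corresponds to $\tau\mapsto(2\tau+1)/(2-\tau)$, so $f(z)$ and $f(qz)$ satisfy the modular equation of level $5$. The series $f$ is differentially algebraic. It has a natural boundary, so it is not algebraic over $\Theta$. Here the two partial degrees are equal.
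\end{ex}

\appendix
\section{Finiteness of balances}\label{app}

Let $R$ be a finitely generated $\C$-algebra with a derivation $\delta$. A \emph{solution} is a differential homomorphism $\psi:R\to\mathbb F=\kappa((t^{1/e}))$, for some $\kappa$ and $e$. The space $\Omega_R\otimes_\psi\mathbb F$ carries the connection defined by $\nabla(da)=d(\delta a)$, which is dual to the variational equation. We call $\psi$ \emph{log-free} if this space is spanned by horizontal vectors.

The idea of the next lemma is that an unbounded exponent $s$ would behave like a parameter, and differentiating $t^s$ with respect to $s$ creates a logarithm.

\begin{lem}\label{lem:orders}
Let $g\in R$. As $\psi$ ranges over the log-free solutions with $\psi(g)\neq0$, the number $\ord_t\psi(g)$ takes only finitely many values.
\end{lem}

\begin{proof}
Suppose that log-free solutions $\psi_i$, $i\geq1$, give pairwise distinct orders $s_i$. We adjoin to $R$ a variable $t$ with $\delta t=1$ and $\psi_i(t)=t$, and we set $\theta=t\delta$. We choose a minimal closed subset of $\mathrm{Spec}\,R$ containing the points $\ker\psi_i$ for infinitely many $i$, and keep only these $i$. Its ideal is prime and is the intersection of these kernels, so we may divide $R$ by it. The $\psi_i$ remain log-free. Now $R$ is a domain, of dimension $n$ say, and any given nonzero element is killed by only finitely many $\psi_i$. So we may localize $R$ freely.

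Set $s=\theta g/g$ and $u=\theta s$. If $u\neq0$, set $w_j=\theta^j(\theta u/u)$ for $0\leq j<n$; if $u=0$, the conditions on $u$ and the $w_j$ below are to be omitted. Let $Z$ be a projective model of $\mathrm{Frac}\,R$ on which $s$ and the $w_j$ are morphisms to $\PP^1$, and on which the zeros and poles of $t$ and $u$ form a simple normal crossing divisor. We localize $R$ so that $\mathrm{Spec}\,R\subset Z$ and $g,t,u$ are invertible. The restrictions of $s$ to $Z$ and to the strata of the divisor have finitely many critical values. We fix $\psi=\psi_i$ such that $s_i$ is not one of them.

Let $\cO=\kappa[[t^{1/e}]]$, with maximal ideal $\mathfrak m$. The solution $\psi$ extends to an arc $\mathrm{Spec}\,\cO\to Z$. At its center, $s=s_i$, $u=0$ and the $w_j$ are regular. By the choice of $i$, there is a regular vector field $\xi$ near the center, tangent to the divisor, such that $\xi s=1$. The derivation $\psi\circ(\xi-\frac{\xi t}t\theta)$ kills $t$. It defines a linear form $\lambda$ on $V=\Omega_{R/\C[t]}\otimes_\psi\mathbb F$ such that
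\begin{equation}\label{eq:lambda}
\lambda(ds)\in\cO^\times,\qquad\lambda(du/u)\in\cO,\qquad\lambda(dw_j)\in\cO.
\end{equation}

The space $V$ has a horizontal basis, in which $T=t\nabla$ acts as $t\,d/dt$, and $T(da)=d(\theta a)$ for $a\in R$. Let $\Lambda$ be the $\cO$-module generated by all the $T^j(du/u)$, with $\Lambda=0$ if $u=0$. It is bounded, hence free of rank at most $n$. The operator $T$ acts linearly on $\Lambda/\mathfrak m\Lambda$. By the Cayley--Hamilton theorem and Nakayama's lemma, $\Lambda$ is generated by $du/u$ and the $dw_j$. So $\lambda(\Lambda)\subset\cO$.

Write $\omega=dg/g=\sum_a\omega_at^a$, with horizontal $\omega_a$. We have $T^2\omega=du\in\mathfrak m\Lambda$. Interpolating $1/a$ at finitely many exponents $a\neq0$, we see that $T\omega=\sum a\,\omega_at^a$ is a $t$-adic limit of vectors $Q(T)T^2\omega$ with $Q\in\Q[X]$. The module $\mathfrak m\Lambda$ is closed and $T$-stable, so $ds=T\omega\in\mathfrak m\Lambda$. Hence $\lambda(ds)\in\mathfrak m$, which contradicts \eqref{eq:lambda}.
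\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:balances}]
Every finite subset of $E$ lies in a finitely generated differential subalgebra $R$ with fraction field $E$. Let $\psi:E\to\mathbb F$ define a balance, normalized as in Section~\ref{sec:balances}, and let $c_1,\dots,c_{n-1}$ be a transcendence basis of $\kappa_0$. The continuous derivations $\partial/\partial t$ and $\partial/\partial c_j$ of $\mathbb F$ commute with $d/dt$. Their restrictions to $E$ are linearly independent, because $t$ and the $c_j$ lie in $\widehat E$. So they form a horizontal basis of the dual of $\Omega_R\otimes\mathbb F$, and $\psi$ is log-free.

\emph{The integer $e$ is bounded.} Let $\ell$ be a prime divisor of $e$. Let $\psi'$ be obtained from $\psi$ by multiplying $t^{1/e}$ by a primitive $\ell$-th root of unity. Then $\psi\otimes\psi'$ is a log-free solution of $R\otimes_\C R$. Some member $a$ of a fixed generating set of $R$ satisfies $\psi(a)\neq\psi'(a)$, and the order of $\psi(a)-\psi'(a)$ is $m/e$ with $\ell\nmid m$. By Lemma~\ref{lem:orders}, these orders have a common denominator independent of the balance and of $\ell$. This denominator is divisible by $e$.

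\emph{Discrepancies are bounded.} We cover $X$ by finitely many open sets with \'etale coordinates $x_1,\dots,x_n$. For a balance centered in such a set, let
$$J=\det\frac{\partial(\psi x_1,\dots,\psi x_n)}{\partial(t,c_1,\dots,c_{n-1})}\neq0.$$
The discrepancy of the balance over $X$ is the order of $dx_1\wedge\dots\wedge dx_n$ along the corresponding divisor, namely $e\ord_tJ+e-1$. By Liouville's formula, $dJ/dt=\psi(b)J$, where $b=\sum_i\partial(\delta x_i)/\partial x_i$. We may assume that $b\in R$. We set $\delta y=by$ and extend $\psi$ to $R[y]$ by $y\mapsto J$. This solution is log-free, the additional horizontal derivation being $\psi\circ y\,\partial/\partial y$. By Lemma~\ref{lem:orders}, $\ord_tJ$ is bounded, and so is the discrepancy.

\emph{Conclusion.} A branched balance whose center is a divisor lies above a pole of $\delta$, so there are finitely many of them. It remains to show that only finitely many balances have a center of codimension at least $2$.

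On any model, such a center lies in the singular locus of the foliation defined by $\delta$, which has codimension at least $2$. Indeed, suppose that the foliation is nonsingular at the generic point $P$ of the center. Then $\xi=(\delta x_1)^{-1}\delta$ is regular at $P$ for some coordinate $x_1$. Taylor's formula gives $\psi(a)=\sum_m(\xi^ma)(P)\tau^m/m!$ for $a\in\cO_P$, where $\tau=\psi(x_1)-x_1(P)$. So the residue field of the balance is that of $P$, and $P$ has codimension $1$.

Suppose that infinitely many balances are centered in codimension at least $2$. Let $Z$ be a minimal closed subset of the singular locus containing the centers of infinitely many of them. It is irreducible, and almost all these centers meet its smooth locus. We remove the singular points of $Z$ and blow up $Z$. The discrepancy of each of these balances drops by at least $1$. Their new centers lie in the exceptional divisor, so all but at most one have codimension at least $2$. We can therefore repeat the construction indefinitely. This is impossible, since the discrepancies are nonnegative and were initially bounded.
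\end{proof}

\end{document}
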